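\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gbar}{\overline{\mathcal{G}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem*{claim}{Claim}

\title[Stability preserves hyperbolicity]{Hyperbolicity in stable families of endomorphisms of $\mathbf{P}^k$, from eigenvalue gaps and limit maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

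\begin{document}

\begin{abstract}
A connected stable family of rational maps which contains one hyperbolic map consists entirely of hyperbolic maps. For endomorphisms of complex projective space, with stability in the sense of Berteloot--Bianchi--Dupont, this was known for polynomial skew products. We prove it for all families, in every dimension.

More generally, we show that every expanding subset of the Julia set persists over the whole of a stable family, and so does every ergodic measure on the Julia set with positive Lyapunov exponents. The approach has a parallel in the theory of dominated representations: we construct a limit map, obtain a uniform eigenvalue gap on periodic orbits, and convert it into a singular value gap.
\end{abstract}

\maketitle

\section{Introduction}

Stability for holomorphic families $(f_t)_{t\in M}$ of endomorphisms of $\proj^k=\proj^k(\C)$ was defined by Berteloot--Bianchi--Dupont \cite{BBD}, extending the theory of Ma\~n\'e--Sad--Sullivan \cite{MSS} and Lyubich \cite{Lyu} for rational maps. It concerns the Julia set $J_t$, which is the support of the equilibrium measure $\mu_t$. A family is {\bf stable} if the sum of the Lyapunov exponents of $\mu_t$ is a pluriharmonic function of $t$.

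The basic examples come from a condition on singular values. Write $\sigma_k(A)$ for the smallest singular value of $A$. A compact set $E$ with $f(E)\subset E$ is {\bf expanding} if there are $C,c>0$ with
\[ \sigma_k(D_zf^n)\geq Ce^{cn}\qquad\text{for all } z\in E,\ n\geq0, \]
and $f$ is {\bf hyperbolic} if its Julia set is expanding. Expanding sets move holomorphically under small perturbations \cite{Jon}.

When $k=1$, hyperbolicity at one parameter spreads to the whole component of the stability locus. The usual proof uses the $\lambda$-lemma, together with a description of hyperbolicity in terms of finitely many critical orbits. Neither is available when $k\geq2$. Astorg--Bianchi \cite{AB} took up the question of whether stability still preserves hyperbolicity, and showed that it does for polynomial skew products of $\C^2$. Berger--Dujardin \cite{BD} had earlier proved the corresponding statement for polynomial automorphisms of $\C^2$. To our knowledge the question has remained open for general endomorphisms, even of $\proj^2$. We answer it:

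\begin{introthm}[Corollary \ref{cor:hyp}] \label{intro:hyp}
Let $(f_t)_{t\in M}$ be a stable family of endomorphisms of $\proj^k$ of degree $d\geq2$, over a connected complex manifold $M$. If some $f_{t_0}$ is hyperbolic, then every $f_t$ is hyperbolic, and $f_t|_{J_t}$ is topologically conjugate to $f_{t_0}|_{J_{t_0}}$.
\end{introthm}

This is a case of a statement about arbitrary stable families, which need not have any hyperbolic member.

\begin{introthm}[Theorem \ref{thm:sets}] \label{intro:sets}
Let $(f_t)_{t\in M}$ be stable, with $M$ connected and simply connected, and let $E\subset J_{t_0}$ be expanding for $f_{t_0}$. Then $E$ moves holomorphically over all of $M$, through expanding subsets of the $J_t$, by a motion which conjugates the dynamics.
\end{introthm}

For $E$ a repelling cycle, this is proved in \cite{BBD} when $k=2$ or $M$ is open in the space of all endomorphisms. We understand that Berteloot and Buff have since removed that restriction, and we claim no novelty for individual cycles. What Theorem \ref{intro:sets} adds is control of all the orbits in $E$, with uniform constants.

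Our last result is a non-uniform counterpart. Bianchi--Rakhimov \cite{BR} proved it for measures of entropy greater than $(k-1)\log d$. They also proved a local version for measures with positive exponents which do not charge the postcritical set.

\begin{introthm}[Theorem \ref{thm:measures}] \label{intro:measures}
Let $(f_t)_{t\in M}$ be as in Theorem \ref{intro:sets}, and let $\nu$ be an ergodic probability measure on $J_{t_0}$ whose Lyapunov exponents are all positive. Then $\nu$-almost every point moves holomorphically over $M$, equivariantly and without collisions, and the exponents of the transported measure are positive at every parameter.
\end{introthm}

The plan for Theorems \ref{intro:hyp} and \ref{intro:sets} parallels a result of Zhu \cite{Zhu}. Building on Kassel--Potrie \cite{KP} and Gu\'eritaud--Guichard--Kassel--Wienhard \cite{GGKW}, he obtains the singular value gaps which define a relatively dominated representation from two other pieces of data: a limit map, and a uniform gap in eigenvalues. The advantage for us is that both of these survive analytic continuation in $t$.

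Here a subshift coding $E$ takes the place of the boundary of the group, and the gap lies between $1$ and the smallest eigenvalue of a cycle. We show that the limit map extends to every parameter and stays H\"older. As a consequence, a set of positive $\mu_t$-measure approaches each coded cycle, under backward iteration, at a fixed exponential rate. Since $\mu_t$ does not charge submanifolds, every eigenvalue must be at least as large as that rate requires. To pass from eigenvalues to singular values, which in \cite{Zhu} is done using property U, we use a theorem of Kalinin \cite{Kal}.

Some of the ingredients have other precedents. The normal family of graphs in \S\ref{sub:graphs} is from \cite{BBD}. Propagation of exponential estimates through a stable family by potential theory appears in \cite{BD}, and Gauthier--Taflin--Vigny \cite{GTV} follow particular hyperbolic sets through stable families. The effect of a H\"older conjugacy on periodic data is studied, for real diffeomorphisms, in \cite{Gog}.

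\subsection*{Organization}
The results we quote, and a propagation lemma, are in \S\ref{sec:prelim}. We build the limit maps in \S\ref{sec:limit} and prove the eigenvalue gap in \S\ref{sec:gap}. Theorems \ref{intro:hyp} and \ref{intro:sets} follow in \S\ref{sec:sets}. Theorem \ref{intro:measures} is proved in \S\ref{sec:measures}, which relies only on \S\ref{sec:prelim} and Lemma \ref{lem:mass}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Equilibrium measures} \label{sub:equilibrium}

Let $f$ be a holomorphic endomorphism of $\proj^k$ of algebraic degree $d\geq2$, with equilibrium measure $\mu$ and Julia set $J=\operatorname{supp}\mu$. Its {\bf postcritical set} is the union of the images of the critical set under $f^n$, $n\geq1$; no closure is taken. We use the following facts, for which see \cite[\S1]{DS}.
\begin{enumerate}[(E1)]
\item $f^{-1}(J)=J$ and $f^*\mu=d^k\mu$. In particular $f$ sends $\mu$-null sets to $\mu$-null sets.
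\item $\mu$ gives no mass to pluripolar sets, and so none to local complex submanifolds of dimension less than $k$.
\item If $a$ is not postcritical, then $d^{-kn}\sum_{f^n(z)=a}\delta_z$ converges weakly to $\mu$.
\end{enumerate}

A {\bf backward orbit} of $y$ is a sequence $(y_{-n})_{n\geq0}$ with $y_0=y$ and $f(y_{-n-1})=y_{-n}$.

\subsection{Stable families}

A holomorphic family is a holomorphic map $(t,z)\mapsto f_t(z)$ from $M\times\proj^k$ to $\proj^k$ such that each $f_t$ has degree $d\geq2$. Set $L(t):=\int\log|\Jac f_t|\,d\mu_t$.

\begin{defn}[\cite{BBD}]
The {\bf bifurcation locus} of the family is the support of $dd^cL$. The family is {\bf stable} if this locus is empty.
\end{defn}

A stable family over a simply connected base carries an equilibrium lamination. We need only one leaf of it.

\begin{thm}[\cite{BBD}, \cite{Bia}; see also \cite{BR}] \label{thm:leaf}
If the family is stable and $M$ is connected and simply connected, there is a holomorphic map $a\colon M\to\proj^k$ such that, for every $t$, the point $a(t)$ lies in $J_t$ and is not postcritical for $f_t$.
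\end{thm}

Except in Corollaries \ref{cor:hyp} and \ref{cor:boundary}, we assume from now on that the family is stable, that $M$ is connected and simply connected, and that such a map $a$ has been fixed.

\subsection{A normal family of graphs} \label{sub:graphs}

For a holomorphic map $\gamma\colon M\to\proj^k$, let $f\gamma$ denote the map $t\mapsto f_t(\gamma(t))$. Let $\G_n$ be the set of $\gamma$ with $f^n\gamma=a$, and let $\G:=\bigcup_{n\geq1}\G_n$. Write $\Gbar$ for the closure of $\G$ under locally uniform convergence.

The map $(t,z)\mapsto(t,f_t^n(z))$ is an unramified covering over the graph of $a$, which is simply connected. So $\G_n$ has $d^{kn}$ elements, their graphs are disjoint, and their values at $t$ are exactly the points of $f_t^{-n}(a(t))$. In particular:
\begin{itemize}
\item[($*$)] if $V\subset M$ is open and connected, $\gamma\in\G$, and $\eta\colon V\to\proj^k$ is continuous with $f^n\eta=\gamma$ on $V$, then $\eta$ is the restriction of an element of $\G$.
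\end{itemize}
By (E1), every $\gamma\in\Gbar$ satisfies $\gamma(t)\in J_t$ for all $t$.

Below, $\dist$ is any Riemannian distance on $\proj^k$. All of these are biLipschitz to the chordal distance $\|z\wedge w\|/(\|z\|\|w\|)$.

\begin{lem} \label{lem:graphs}
\begin{enumerate}[(a)]
\item $\Gbar$ is compact, and hence equicontinuous.
\item If $\gamma\in\Gbar$ and $\gamma(t)$ is non-critical for $f_t$ at one parameter, then it is non-critical at every parameter.
\item Given a non-empty open set $V\subset M$ and $t\in M$, there are $C>0$ and $\alpha=\alpha(V,t)\in(0,1]$ such that, for all $\gamma,\gamma'\in\Gbar$,
\[ \dist(\gamma(t),\gamma'(t))\leq C\Big(\sup_{s\in V}\dist(\gamma(s),\gamma'(s))\Big)^{\alpha}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Over a small coordinate ball $B\subset M$, lift $f_t$ holomorphically to homogeneous polynomial maps $F_t$ of $\C^{k+1}$, and lift $a$ to $\hat a\colon B\to\C^{k+1}\smallsetminus\{0\}$. After shrinking $B$ there is a constant $c$ with
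\[ \big|\log\|F_t(z)\|-d\log\|z\|\big|\leq c\quad\text{and}\quad\big|\log\|\hat a(t)\|\big|\leq c \]
for all $t\in B$ and $z\neq0$. Iterating the first inequality gives $\big|d^{-n}\log\|F_t^n(z)\|-\log\|z\|\big|\leq c$.

Each $\gamma\in\G_n$ has a holomorphic lift $\hat\gamma$ over $B$. Dividing it by a $d^n$-th root of a non-vanishing function, we arrange that $F_t^n(\hat\gamma(t))=\hat a(t)$. Then
\begin{equation} \label{eq:lift}
e^{-2c}\leq\|\hat\gamma\|\leq e^{2c}\quad\text{on } B.
\end{equation}
Montel's theorem gives (a). It also shows that each element of $\Gbar$ has a lift over $B$ which is a limit of such lifts, and so satisfies (\ref{eq:lift}).

For $\gamma\in\G$ the holomorphic function $t\mapsto\Jac F_t(\hat\gamma(t))$ has no zeros, because $a(t)$ is not postcritical. By Hurwitz's theorem, for $\gamma\in\Gbar$ this function vanishes either nowhere or everywhere on $B$. As $M$ is connected, (b) follows.

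For (c), use the chordal distance, and suppose first that $V\subset B$ and $t\in B$. Let $m\leq1$ be the supremum in the statement, which we may assume is positive. The function $v:=\log\|\hat\gamma\wedge\hat\gamma'\|-4c$ is plurisubharmonic, is non-positive on $B$, and is at most $\log m$ on $V$. Let $\phi$ be an automorphism of the ball $B$ taking its center to $t$. The sub-mean value inequality for $v\circ\phi$ gives
\[ v(t)\leq\frac{\vol(\phi^{-1}V)}{\vol(B)}\,\log m. \]
Moreover $\dist(\gamma(t),\gamma'(t))\leq e^{8c}e^{v(t)}$. The ratio of volumes is bounded below as $t$ ranges over a compact subset of $B$, so the estimate is uniform on such subsets. The general case follows by joining $V$ to $t$ with a finite chain of balls.
\end{proof}

\subsection{Eigenvalues and singular values of cocycles}

Write $\lambda_k(A)$ for the smallest modulus of an eigenvalue of $A\in\GL(k,\C)$. Subshifts carry their usual metrics, and $S$ denotes the shift. Given a matrix-valued function $A$ on a subshift, put $A^{(n)}(\omega):=A(S^{n-1}\omega)\cdots A(\omega)$.

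\begin{thm}[{\cite[Th.\,1.3]{Kal}}] \label{thm:kalinin}
Let $\Sigma$ be a two-sided subshift of finite type and let $A\colon\Sigma\to\GL(k,\C)$ be H\"older. Suppose $\lambda_k(A^{(p)}(\omega))\geq e^{\chi p}$ whenever $S^p\omega=\omega$. Then for each $\eps>0$ there is $C>0$ such that $\sigma_k(A^{(n)}(\omega))\geq Ce^{(\chi-\eps)n}$ for all $\omega\in\Sigma$ and $n\geq0$.
\end{thm}

Kalinin states this for real matrices, which covers $\GL(k,\C)\subset\GL(2k,\mathbb{R})$, and for any homeomorphism with the closing property. Transitivity is not required. For a gap between two consecutive eigenvalues the analogous statement needs further hypotheses (see \cite{KP,Bac}), but we only compare $\lambda_k$ with a constant.

\section{Limit maps for expanding sets} \label{sec:limit}

Fix $t_0\in M$, write $f_0:=f_{t_0}$, and let $E\subset J_{t_0}$ be a non-empty expanding set. We first recall the usual coding of $E$ for parameters close to $t_0$.

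For $N$ large, $Df_0$ strictly expands the Hermitian metric $\sum_{j=0}^{N-1}\|Df_0^j(v)\|^2$ at the points of $E$. We measure distances in this metric. By compactness there are $\kappa\in(0,1)$ and $r>0$, with $3r$ less than the convexity radius, such that for each $z\in E$:
\begin{itemize}
\item $f_0$ is injective on $B(z,2r)$;
\item $f_0$ has an inverse branch on $B(f_0(z),3r)$ which sends $f_0(z)$ to $z$ and whose derivative has norm less than $\kappa$.
\end{itemize}

Put $\eps:=(1-\kappa)r/3$. Take $\delta\in(0,\eps/2)$ such that $f_0$ sends points at distance at most $\delta$ to points at distance at most $\eps/2$, and let $Z\subset E$ be a finite $\delta$-dense set. Call $(z,z')\in Z^2$ {\bf admissible} if $\dist(f_0(z),z')\leq\eps$. Let $\Sigma^+$ and $\Sigma$ be the one-sided and two-sided subshifts of finite type which this defines.

Now choose a ball $V$ about $t_0$ so small that, for $t\in V$:
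\begin{enumerate}[(V1)]
\item for each $z\in Z$ the branch above continues to a $\kappa$-Lipschitz inverse branch $g_{z,t}$ of $f_t$ on $B(f_0(z),2r)$, depending holomorphically on $t$, with $\dist(g_{z,t}(f_0(z)),z)\leq\eps$;
\item $\dist(\gamma(t),\gamma(t_0))<r/2$ for every $\gamma\in\Gbar$.
\end{enumerate}
The second condition can be met by Lemma \ref{lem:graphs}(a).

Let $B_z$ be the closed ball of radius $r$ about $z$. If $(z,z')$ is admissible then $g_{z,t}(B_{z'})\subset B_z$, since $\kappa(r+\eps)+\eps<r$. For $\omega\in\Sigma^+$ and $t\in V$, set
\[ g^n_{\omega,t}:=g_{\omega_0,t}\circ\dots\circ g_{\omega_{n-1},t}\colon B_{\omega_n}\to B_{\omega_0}. \]
The images of these maps are nested compact sets of diameter at most $2r\kappa^n$. Let $\xi_t(\omega)$ be their common point.

\begin{prop} \label{prop:limit}
For each $\omega\in\Sigma^+$, the map $t\mapsto\xi_t(\omega)$ extends from $V$ to a unique element of $\Gbar$. For every $t\in M$, the resulting {\bf limit map} $\xi_t\colon\Sigma^+\to J_t$ is H\"older, satisfies $f_t\circ\xi_t=\xi_t\circ S$, and avoids the critical set of $f_t$. Moreover $E\subset\xi_{t_0}(\Sigma^+)$.
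\end{prop}

\begin{proof}
Since $Z\subset J_{t_0}$, (E3) provides for each $z\in Z$ some $\gamma_z\in\G$ with $\gamma_z(t_0)\in B(z,r/2)$. By (V2), $\gamma_z(V)\subset B_z$. By ($*$), the maps $t\mapsto g^n_{\omega,t}(\gamma_{\omega_n}(t))$ are restrictions of elements of $\G$, and on $V$ they converge to $\xi_t(\omega)$. Compactness of $\Gbar$ gives the extension, and the identity theorem gives its uniqueness.

The relation $f_t(\xi_t(\omega))=\xi_t(S\omega)$ holds on $V$, and hence on $M$. The point $\xi_{t_0}(\omega)$ lies in the image of an inverse branch of $f_0$, so it is non-critical. By Lemma \ref{lem:graphs}(b), so is $\xi_t(\omega)$ for every $t$.

If $\omega$ and $\omega'$ agree in positions $0,\dots,n$, then $\dist(\xi_s(\omega),\xi_s(\omega'))\leq2r\kappa^n$ for all $s\in V$. Lemma \ref{lem:graphs}(c) gives $\dist(\xi_t(\omega),\xi_t(\omega'))\leq C\kappa^{\alpha n}$, with $C$ and $\alpha$ independent of $\omega$, $\omega'$ and $n$. So $\xi_t$ is H\"older.

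Finally let $x\in E$, and choose $\omega_n\in Z$ within $\delta$ of $x_n:=f_0^n(x)$. Then $\omega\in\Sigma^+$. The points $x_n$ and $g_{\omega_n,t_0}(x_{n+1})$ lie in $B(\omega_n,2r)$ and have the same image under $f_0$, so they are equal. Hence $x=g^n_{\omega,t_0}(x_n)$ for all $n$, which says that $x=\xi_{t_0}(\omega)$.
\end{proof}

\section{Limit maps imply eigenvalue gaps} \label{sec:gap}

We keep the notation of \S\ref{sec:limit}.

\begin{prop} \label{prop:gap}
Fix $t\in M$ and put $\theta:=\kappa^{\alpha(V,t)}<1$. If $\omega\in\Sigma^+$ and $S^p\omega=\omega$, then
\[ \lambda_k\big(D_{\xi_t(\omega)}f_t^p\big)\geq\theta^{-p}. \]
\end{prop}

The proof compares two lemmas. The first says that backward contraction near $t_0$ produces, at every parameter, a large set of points which are contracted backwards. It is stated independently of the coding, since we use it again in \S\ref{sec:measures}.

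\begin{lem} \label{lem:mass}
Let $(\gamma_{-n})_{n\geq0}$ be a sequence in $\Gbar$, let $V$ be a connected open neighborhood of $t_0$, and let $\Omega\subset\proj^k$ be an open set meeting $J_{t_0}$. Suppose there are $C>0$ and $\kappa\in(0,1)$ with the following property: for each $\gamma\in\G$ with $\gamma(t_0)\in\Omega$ there are continuous maps $\eta_n\colon V\to\proj^k$ such that, on $V$,
\[ \eta_0=\gamma,\qquad f\eta_{n+1}=\eta_n,\qquad\dist(\eta_n,\gamma_{-n})\leq C\kappa^n. \]

Then for each $t\in M$ there are $C'>0$ and a compact set $Y$ with $\mu_t(Y)>0$, such that every $y\in Y$ has a backward orbit under $f_t$ with
\[ \dist(y_{-n},\gamma_{-n}(t))\leq C'\kappa^{\alpha(V,t)n}\qquad\text{for all } n\geq0. \]
\end{lem}

The second says that a small eigenvalue makes such a set negligible.

\begin{lem} \label{lem:null}
Let $g$ be an iterate of $f_t$, let $x$ be a non-critical fixed point of $g$, and let $\beta\in(0,1)$. If $\lambda_k(D_xg)<\beta^{-1}$, then the points which have a backward orbit under $g$ with $\dist(y_{-m},x)=O(\beta^m)$ form a $\mu_t$-null set.
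\end{lem}

We deduce the proposition first, and return to the lemmas afterwards.

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $S^{-n}\omega$ denote the $n$-th preimage of $\omega$ within its periodic orbit, and put $\gamma_{-n}(s):=\xi_s(S^{-n}\omega)$. Let $\Omega:=B(\omega_0,r/2)$. This meets $J_{t_0}$, because $\omega_0\in E$.

If $\gamma\in\G$ and $\gamma(t_0)\in\Omega$, then $\gamma(V)\subset B_{\omega_0}$ by (V2). So we may define $\eta_n(s):=g^n_{S^{-n}\omega,s}(\gamma(s))$ for $s\in V$. Both $\eta_n(s)$ and $\gamma_{-n}(s)$ lie in $g^n_{S^{-n}\omega,s}(B_{\omega_0})$, which has diameter at most $2r\kappa^n$. Thus Lemma \ref{lem:mass} applies.

Take $n=pm$ in its conclusion, and write $g:=f_t^p$ and $x:=\xi_t(\omega)$. We obtain a set of positive $\mu_t$-measure whose points have backward orbits under $g$ approaching $x$ at rate $O(\theta^{pm})$. By Proposition \ref{prop:limit}, $x$ is a non-critical fixed point of $g$. Lemma \ref{lem:null}, with $\beta=\theta^p$, now forces $\lambda_k(D_xg)\geq\theta^{-p}$.
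\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mass}]
Let $Y$ be the closure of $\{\gamma(t):\gamma\in\G,\ \gamma(t_0)\in\Omega\}$. By (E3), for every $s\in M$ the measures $m_{n,s}:=d^{-kn}\sum_{\gamma\in\G_n}\delta_{\gamma(s)}$ converge to $\mu_s$. By construction $m_{n,t}(Y)\geq m_{n,t_0}(\Omega)$. Since $Y$ is closed and $\Omega$ is open,
\[ \mu_t(Y)\geq\limsup_n m_{n,t}(Y)\geq\liminf_n m_{n,t_0}(\Omega)\geq\mu_{t_0}(\Omega)>0. \]

Let $\gamma\in\G$ with $\gamma(t_0)\in\Omega$. By ($*$) the maps $\eta_n$ extend to elements of $\G$, and the relations $\eta_0=\gamma$ and $f\eta_{n+1}=\eta_n$ persist on $M$. By Lemma \ref{lem:graphs}(c), $(\eta_n(t))_n$ is a backward orbit of $\gamma(t)$ with the required bound, and $C'$ does not depend on $\gamma$. A diagonal argument extends the conclusion to the closure $Y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:null}]
This is the strong unstable manifold theorem, whose standard proof we recall. Work in a chart centered at $x$. Let $h$ be the local inverse of $g$ fixing $x$, and let $T:=D_xh$. The spectral radius of $T$ exceeds $\beta$. Choose $b\in(\beta,1)$ which is smaller than this spectral radius and is not the modulus of an eigenvalue of $T$. Split $\C^k=E_-\oplus E_+$ according to whether the eigenvalues have modulus less than or greater than $b$. Then $\dim E_-<k$.

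Let $\ell_b$ be the Banach space of sequences $(w_m)_{m\geq0}$ in $\C^k$ with norm $\sup_m b^{-m}|w_m|$, and let $\pi_-$ be the projection to $E_-$. The map
\[ \Phi(w):=\Big(\big(w_{m+1}-h(w_m)\big)_{m\geq0},\ \pi_-(w_0)\Big) \]
is holomorphic from a neighborhood of $0$ in $\ell_b$ to $\ell_b\times E_-$. Its derivative at $0$ is invertible: the equation $w_{m+1}-Tw_m=u_m$ is solved forwards from $m=0$ in $E_-$, and backwards from $m=\infty$ in $E_+$, by geometrically convergent sums. By the inverse function theorem, the initial points of the $h$-orbits of small norm in $\ell_b$ form a holomorphic graph $W$ over a neighborhood of $0$ in $E_-$.

Suppose $\dist(y_{-m},x)=O(\beta^m)$. Since $\beta<b$, a sufficiently late tail of $(y_{-m})$ is an $h$-orbit of arbitrarily small norm in $\ell_b$. Hence $y_0\in\bigcup_m g^m(W)$. This union is $\mu_t$-null by (E1) and (E2).
\end{proof}

\section{Expansion from eigenvalue gaps} \label{sec:sets}

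\begin{thm}[Theorem \ref{intro:sets}] \label{thm:sets}
Let $E\subset J_{t_0}$ be expanding. There is a continuous map $(t,x)\mapsto h_t(x)$ from $M\times E$ to $\proj^k$, holomorphic in $t$, with $h_{t_0}=\mathrm{id}$, such that for every $t\in M$:
\begin{enumerate}[(i)]
\item $h_t$ is injective and $f_t\circ h_t=h_t\circ f_{t_0}$;
\item $h_t(E)$ is contained in $J_t$ and is expanding for $f_t$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $t\in M$. We first show that the compact forward-invariant set $\Lambda_t:=\xi_t(\Sigma^+)\subset J_t$ is expanding.

Cover $\proj^k$ by finitely many open sets, each relatively compact in a coordinate chart. Since $\xi_t$ is uniformly continuous, we can assign to each $\omega\in\Sigma^+$ one of these sets containing $\xi_t(\omega)$, in a locally constant way. Let $A(\omega)$ be the matrix of $D_{\xi_t(\omega)}f_t$ in the charts assigned to $\omega$ and $S\omega$. By Proposition \ref{prop:limit}, $A$ is H\"older and takes values in $\GL(k,\C)$. The product $A^{(n)}(\omega)$ represents $D_{\xi_t(\omega)}f_t^n$, and the singular values of the two agree up to a uniform factor.

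Regard $A$ as a function on $\Sigma$ by ignoring the negative coordinates. By Proposition \ref{prop:gap}, the hypothesis of Theorem \ref{thm:kalinin} holds with $\chi=-\log\theta>0$. Therefore there is $C>0$ with
\begin{equation} \label{eq:expansion}
\sigma_k(A^{(n)}(\omega))\geq Ce^{\chi n/2}
\end{equation}
for all $n$ and all $\omega\in\Sigma^+$ which extend to an element of $\Sigma$. An arbitrary $\omega\in\Sigma^+$ repeats a symbol among its first $|Z|+1$ entries, so $S^{|Z|}\omega$ does extend. As $A^{-1}$ is bounded, (\ref{eq:expansion}) holds on all of $\Sigma^+$ after decreasing $C$. Thus $\Lambda_t$ is expanding.

\begin{claim}
If $\xi_t(\omega)=\xi_t(\omega')$ at one parameter $t$, then $\xi_s(\omega)=\xi_s(\omega')$ for all $s\in M$.
\end{claim}
\begin{proof}[Proof of claim]
Use a metric adapted to the expanding set $\Lambda_t$, as in \S\ref{sec:limit}. There are $\rho>0$ and $K>1$ such that, for $s$ near $t$, the map $f_s$ multiplies distances by at least $K$ on each ball of radius $\rho$ centered in $\Lambda_t$. By the equicontinuity of $\Gbar$, for $s$ near $t$ and all $n$, both $\xi_s(S^n\omega)$ and $\xi_s(S^n\omega')$ lie within $\rho$ of $\xi_t(S^n\omega)=\xi_t(S^n\omega')$. Hence $K^n\dist(\xi_s(\omega),\xi_s(\omega'))\leq2\rho$ for all $n$. So the two maps agree near $t$, and therefore on $M$.
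\end{proof}

By the claim, the formula $h_t(\xi_{t_0}(\omega)):=\xi_t(\omega)$ defines a bijection $\Lambda_{t_0}\to\Lambda_t$. It conjugates $f_{t_0}$ to $f_t$ and is holomorphic in $t$. It is continuous, because $\xi_{t_0}\colon\Sigma^+\to\Lambda_{t_0}$ is a quotient map, and joint continuity follows from equicontinuity in $t$. It remains to restrict to $E\subset\Lambda_{t_0}$.
\end{proof}

\begin{cor}[Theorem \ref{intro:hyp}] \label{cor:hyp}
Let $(f_t)_{t\in M}$ be stable with $M$ connected, and suppose $f_{t_0}$ is hyperbolic. Then every $f_t$ is hyperbolic, and $f_t|_{J_t}$ is topologically conjugate to $f_{t_0}|_{J_{t_0}}$.
\end{cor}

\begin{proof}
Passing to the universal cover, we may assume $M$ is simply connected. Apply Theorem \ref{thm:sets} to $E=J_{t_0}$. It suffices to show that the compact set $E_t:=h_t(J_{t_0})\subset J_t$ is all of $J_t$.

The set $J_{t_0}$ is totally invariant and contains no critical point, so each of its points has $d^k$ distinct preimages in it. By the conjugacy, each point of $E_t$ has $d^k$ distinct $f_t$-preimages in $E_t$. These are all of its preimages, so $f_t^{-1}(E_t)=E_t$. Since $E_t$ contains no critical point, it then contains no postcritical point. Applying (E3) to any point of $E_t$ shows that $\mu_t$ is supported in $E_t$.
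\end{proof}

\begin{cor} \label{cor:boundary}
In any holomorphic family of endomorphisms of $\proj^k$, a non-hyperbolic parameter which is a limit of hyperbolic parameters lies in the bifurcation locus.
\end{cor}

\begin{proof}
Otherwise the family is stable over a ball about that parameter, and Corollary \ref{cor:hyp} applies to this ball.
\end{proof}

\section{Measures with positive exponents} \label{sec:measures}

For measures, the role of Lemma \ref{lem:null} is played by Pesin's unstable manifold theorem, in the following form.

\begin{thm}[\cite{Rue}, \cite{QXZ}] \label{thm:pesin}
Let $g$ be an endomorphism of $\proj^k$, and let $\nu$ be an ergodic probability measure with $\log|\Jac g|\in L^1(\nu)$. Let $u$ be the number of positive Lyapunov exponents of $\nu$, counted with complex multiplicity. For almost every backward orbit $(x_{-n})$, with respect to the natural extension of $\nu$, the points $y$ having a backward orbit with
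\[ \limsup_{n\to\infty}\frac1n\log\dist(y_{-n},x_{-n})<0 \]
lie in a countable union of images, under iterates of $g$, of local complex submanifolds of dimension $u$.
\end{thm}

The references treat smooth maps; the local unstable manifolds are complex because $g$ is holomorphic. The argument below also uses the contraction of tubes around typical graphs, a technique from \cite{BBD} and \cite{BR}, for which we give the details.

\begin{thm}[Theorem \ref{intro:measures}] \label{thm:measures}
Let $\nu$ be an ergodic $f_{t_0}$-invariant probability measure on $J_{t_0}$ whose exponents are all positive. There are a forward-invariant Borel set $X\subset J_{t_0}$ with $\nu(X)=1$ and injective Borel maps $h_t\colon X\to J_t$, for $t\in M$, such that:
\begin{enumerate}[(i)]
\item $h_t(x)$ is holomorphic in $t$, $h_{t_0}=\mathrm{id}$, and $f_t\circ h_t=h_t\circ f_{t_0}$;
\item for every $t\in M$, all the exponents of $(h_t)_*\nu$ are positive.
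\end{enumerate}
\end{thm}

\begin{proof}
Let $\K:=\bigcap_{N\geq1}\overline{\bigcup_{n\geq N}\G_n}$. This is a compact metrizable subset of $\Gbar$, and $\gamma\mapsto f\gamma$ maps it continuously into itself. By (E3), evaluation at $t_0$ maps $\K$ onto $J_{t_0}$. Hence $\nu$ lifts to an ergodic invariant probability measure $\tilde\nu$ on $\K$. Let $\nu_t$ be the image of $\tilde\nu$ under evaluation at $t$. Statements about almost every orbit $(\gamma_n)_{n\in\mathbb{Z}}$ refer to the natural extension of $\tilde\nu$. This is ergodic, and evaluation at $t$ sends it to the natural extension of $\nu_t$.

We begin with integrability. The exponents of $\nu$ are finite, so $\log|\Jac f_{t_0}|\in L^1(\nu)$. By Lemma \ref{lem:graphs}(b), almost every $\gamma$ is therefore non-critical at every parameter. For such $\gamma$, in the notation of the proof of that lemma, $\log|\Jac F_t(\hat\gamma(t))|$ is pluriharmonic in $t$. By (\ref{eq:lift}) it is uniformly bounded above, and differs from $\log|\Jac f_t(\gamma(t))|$ by a uniformly bounded amount. Harnack's inequality gives, for each compact $Q\subset M$,
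\[ \sup_{t\in Q}\big|\log|\Jac f_t(\gamma(t))|\big|\leq C_Q\Big(1+\big|\log|\Jac f_{t_0}(\gamma(t_0))|\big|\Big). \]
It follows that $\log|\Jac f_t|\in L^1(\nu_t)$ for all $t$, and that $\sup_{t\in Q}\big|\log\|(D_{\gamma(t)}f_t^N)^{-1}\|\big|$ is $\tilde\nu$-integrable for every $N$.

Say that an orbit $(\gamma_n)$ {\bf contracts over} a ball $V\Subset M$ if there are $r,C>0$ and $\kappa\in(0,1)$ such that, for all $s\in V$ and $n\geq0$, the inverse branch $g_{n,s}$ of $f_s^n$ sending $\gamma_0(s)$ to $\gamma_{-n}(s)$ is defined on $B(\gamma_0(s),r)$ and maps it into $B(\gamma_{-n}(s),C\kappa^n)$. These branches depend holomorphically on $s$.

\begin{claim}
If the exponents of $\nu_t$ are positive, then almost every orbit contracts over some fixed ball $V$ about $t$.
\end{claim}
\begin{proof}[Proof of claim]
Choose $N$ with $\int\log\|(Df_t^N)^{-1}\|\,d\nu_t<0$. By dominated convergence there is a ball $V$ about $t$ such that
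\[ m(\gamma):=\sup_{s\in V}\|(D_{\gamma(s)}f_s^N)^{-1}\| \]
satisfies $\int\log m\,d\tilde\nu<0$. Put $m_j:=m(\gamma_{-jN})$. By Birkhoff's theorem, for a set of orbits of positive measure the averages $\frac1j\sum_{i=1}^j\log m_i$ converge to a negative limit. Fix such an orbit, and call the limit $-3\eps$. Then $\frac1j\log m_j\to0$, and $\prod_{i=1}^j(e^\eps m_i)\leq Ce^{-\eps j}$ for some $C$ and all $j\geq0$.

The maps $f_s^N$, $s\in V$, are uniformly bounded in $C^2$. By the inverse function theorem there is thus $c>0$ such that the branch of $f_s^{-N}$ from $\gamma_{-jN}(s)$ to $\gamma_{-(j+1)N}(s)$ is defined and $e^\eps m_{j+1}$-Lipschitz on the ball of radius $c\,m_{j+1}^{-2}$. Choose $r$ with $rCe^{-\eps j}<c\,m_{j+1}^{-2}$ for all $j$. By induction, $g_{jN,s}$ is defined and $Ce^{-\eps j}$-Lipschitz on $B(\gamma_0(s),r)$. Composing with $f_s^i$, $0\leq i<N$, deals with the other values of $n$. So this orbit contracts over $V$.

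Finally, if $(\gamma_{n-1})_n$ contracts over $V$ then so does $(\gamma_n)_n$, since $\gamma_{-1}$ is non-critical over the compact set $\overline V$. By ergodicity, almost every orbit contracts over $V$.
\end{proof}

Apply the claim at $t_0$, and take an orbit which contracts over $V$, with constants $r,C,\kappa$. Choose a ball $V_0\subset V$ about $t_0$ on which every element of $\Gbar$ stays within $r/4$ of its value at $t_0$. The hypothesis of Lemma \ref{lem:mass} holds over $V_0$, with $\Omega=B(\gamma_0(t_0),r/2)$ and $\eta_n(s)=g_{n,s}(\gamma(s))$. So for each $t\in M$, the points with a backward orbit exponentially asymptotic to $(\gamma_{-n}(t))$ include a set of positive $\mu_t$-measure. By Theorem \ref{thm:pesin}, (E1) and (E2), the measure $\nu_t$ must have $k$ positive exponents.

The claim now applies at every parameter. Hence $M$ is covered by countably many balls over each of which almost every orbit contracts. We use this to rule out collisions.

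Let $V$ be one of these balls, and choose $r,C,\kappa$ which work for a set of orbits of positive measure. By ergodicity, almost every orbit $(\gamma_n)$ enters this set at infinitely many times $n>0$. Take such an orbit, and suppose $\gamma'\in\K$ and $\gamma'(t)=\gamma_0(t)$ for some $t\in V$. By equicontinuity there is a ball $V'\subset V$ about $t$ on which $\dist(f^n\gamma',\gamma_n)<r$ for all $n\geq0$. At an entry time $n$, the inverse branch from $\gamma_n(s)$ to $\gamma_0(s)$ sends $(f^n\gamma')(s)$ to $\gamma'(s)$. Indeed this holds for $s$ near $t$ by local injectivity, and so on $V'$ by the identity theorem. Thus $\dist(\gamma',\gamma_0)\leq C\kappa^n$ on $V'$ for infinitely many $n$, and $\gamma'=\gamma_0$.

It follows that there is a forward-invariant Borel set $\mathcal{X}\subset\K$ of full measure whose elements have pairwise disjoint graphs. Evaluation at $t_0$ is injective on $\mathcal{X}$, so it is a Borel isomorphism onto a Borel set $X$, and $\nu(X)=1$. Setting $h_t(\gamma(t_0)):=\gamma(t)$ for $\gamma\in\mathcal{X}$ gives (i). Since $(h_t)_*\nu=\nu_t$, it also gives (ii).
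\end{proof}

\end{document}
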